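\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,latexsym,theorem}
\theoremstyle{plain}
\theorembodyfont{\itshape}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theorembodyfont{\rmfamily}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{setup}[theorem]{Setup}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\cK{\mathcal{K}}
\def\cX{\mathcal{X}}
\def\cY{\mathcal{Y}}
\def\ve{\varepsilon}
\def\diam{\operatorname{diam}}
\def\Fat{\mathrm{Fat}}
\def\Pic{\mathrm{Pic}}
\def\qed{\hfill $\Box$ \par\medskip}
\title{\bf K3 Surfaces, Julia Sets and Periodic Points}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Siegel disks and Herman rings prevent the periodic points of a K3 surface
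automorphism from being dense. The question remains whether they are dense in the
Julia set, as they are for rational functions. We prove that this is so for every
smooth member of a sufficiently small projective deformation of a singular Kummer
example: the Julia set, the closure of the saddle periodic points and the support
of the measure of maximal entropy coincide. Moreover, any Fatou component is a
small rotation domain of rank one. These automorphisms are neither Kummer nor
hyperbolic. They occur on open sets of Wehler surfaces and in every Picard number
from $2$ to $20$. The proof combines the topology of continua, the maximum
principle and the invariance of volume.
\end{abstract}

\section{Introduction} \label{sec:intro}
Throughout this article $X$ is a complex K3 surface, $\eta$ is a nowhere vanishing
holomorphic $2$-form on it and $\rho(X)$ is its Picard number.
An automorphism $f$ of $X$ multiplies $\eta$ by a number $\delta(f)$ of modulus
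one, so it preserves the volume form $\eta \wedge \bar{\eta}$.
For projective $X$ the number $\delta(f)$ is a root of unity.
The entropy of $f$ is $\log \lambda(f)$, where $\lambda(f)$ is the spectral radius
of $f^*$ on $H^2(X, \bC)$. Suppose that it is positive.
\par
The {\sl Fatou set} $\Fat(f)$ is the largest open set on which the iterates
$f^n$, $n \in \bZ$, are locally equicontinuous. Its complement $J(f)$ is the
{\sl Julia set}. There is a second candidate for this name, the support $J^*(f)$
of the measure of maximal entropy $\mu_f$ constructed by Cantat \cite{Cantat1}.
This measure is the product of two Green currents, both of which vanish on
$\Fat(f)$, so that
\begin{equation} \label{eqn:incl}
J^*(f) \subset J(f).
\end{equation}
Each component of $\Fat(f)$ is a {\sl rotation domain}: it is preserved by an
iterate of $f$, whose powers are dense in a compact abelian Lie group acting on it.
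The dimension of this group is the {\sl rank} of the domain (see \cite{BS2,BK}).
\par
The Fatou set can be non-empty. McMullen \cite{McMullen} discovered Siegel disks,
which lie in domains of rank two, on non-projective K3 surfaces.
After an example of Oguiso \cite{Oguiso}, Iwasaki and Takada \cite{IT} produced
them in every possible Picard number, and Iwasaki \cite{Iwasaki} constructed many
domains of rank one. For projective $X$ it was conjectured that $J^*(f)$ has full
volume \cite[Conjecture 7.3]{Tosatti}. Cao \cite{Cao} has recently disproved this
by constructing Herman rings, again of rank two.
\par
These results leave open whether the Fatou set is the {\sl only} obstruction, that
is, whether $J(f) = J^*(f)$. As saddle periodic points are equidistributed with
respect to $\mu_f$, this would be the analogue of the theorem of Fatou and Julia
on the density of repelling cycles. For complex H\'enon maps the equality has been
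proved under hyperbolicity assumptions \cite{BS1,Dujardin2}, and for substantially
dissipative maps under weakened forms of hyperbolicity such as a dominated
splitting \cite{LP,GP}. On rational surfaces it can fail \cite{Ushiki}.
On K3 surfaces it has been known, as far as we are aware, only for Kummer
examples, where $\mu_f$ is the normalized volume. In all other cases $\mu_f$ is
singular, by Cantat and Dupont \cite{CD} and Filip and Tosatti \cite{FT}.
\par
A {\sl singular Kummer example} is a pair $(X_0, f_0)$ of the following kind.
The surface $X_0 = A/G$ is the quotient of an abelian surface $A$ by a finite
group $G$ preserving its holomorphic $2$-form, and the minimal resolution of $X_0$
is a K3 surface. The map $f_0$ is induced by an automorphism of $A$ of positive
entropy that normalizes $G$. The lift of $f_0$ to the minimal resolution is a
(projective) {\sl Kummer example}.
A {\sl projective deformation} of $(X_0, f_0)$ consists of a flat projective
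morphism $\cX \to S$ onto a complex manifold, with fiber $X_0$ over a point
$0 \in S$, and an automorphism $F$ of $\cX$ over $S$ extending $f_0$.
We write $f_t$ for the restriction of $F$ to the fiber $X_t$.
The smooth fibers near $0$ are K3 surfaces.

\begin{theorem} \label{thm:main}
For any projective deformation of a singular Kummer example, the following hold
whenever $t$ is sufficiently close to $0$ and $X_t$ is smooth.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item The automorphism $f_t$ has positive entropy and is not a Kummer example.
\item The saddle periodic points of $f_t$ are dense in $J(f_t)$, and
$J(f_t) = J^*(f_t)$.
\item Every component of $X_t \setminus J^*(f_t)$ is a rotation domain of rank one.
The supremum of the diameters of these components tends to $0$ as $t \to 0$.
\end{enumerate}
\end{theorem}
\par
No genericity condition is imposed on $t$. The theorem applies in particular to
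{\sl Wehler surfaces}, by which we mean smooth surfaces of degree $(2,2,2)$ in
$(\bP^1)^3$ whose three projections to $(\bP^1)^2$ are finite.
They form a Zariski open subset of $\bP^{26}$, and each of them carries three
covering involutions $\sigma_1$, $\sigma_2$, $\sigma_3$.

\begin{theorem} \label{thm:ex}
For every word in $\sigma_1$, $\sigma_2$, $\sigma_3$ of positive entropy, there is
a non-empty Euclidean open set of Wehler surfaces on which the corresponding
automorphism $f$ satisfies $J(f) = J^*(f)$.
Moreover, for every integer $r$ with $2 \le r \le 20$ there are a projective K3
surface $X$ with $\rho(X) = r$ and a non-Kummer automorphism $f$ of $X$, of
positive entropy, such that $J(f) = J^*(f)$.
\end{theorem}
\par
These are all the Picard numbers that a projective K3 surface with an automorphism
of positive entropy can have. We do not prove $J = J^*$ for all K3 surface
automorphisms. Nor do we decide whether the domains in Theorem \ref{thm:main},(3)
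ever occur; see Remark \ref{rem:open}.
\par
The difficulty is that the stable and unstable manifolds of a saddle, although
dense in $J(f)$, might run alongside each other in some open set without ever
crossing. Near a Kummer example they are transverse in most places at a fixed
scale, but they fold whenever they pass near a smoothed singularity, and we have no
control of them at small scales. We therefore use connectedness instead of
transversality. The orbits that avoid the singularities are so numerous that their
unstable leaves form a closed wall around the unstable manifold of a saddle, while
their stable leaves meet every small continuum that grows under iteration.
In an open set without homoclinic points, a piece of the wall must thus stay small
forever. By the maximum principle so must the tube it encloses. This tube is then
in the Fatou set, which is incompatible with the invariance of volume.
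\par
The article is organized as follows. Preliminaries on recurrence and homoclinic
points occupy \S \ref{sec:hom}. In \S \ref{sec:crit} we prove a criterion for the
density of saddles that is valid on any K3 surface (Theorem \ref{thm:crit}).
In \S \ref{sec:def} we compare a deformation of a Kummer example with an Anosov map
of the torus, and in \S \ref{sec:cont} we verify the hypotheses of the criterion.
Theorem \ref{thm:main} is proved in \S \ref{sec:JF} and Theorem \ref{thm:ex} in
\S \ref{sec:ex}.

\section{Recurrence and Homoclinic Points} \label{sec:hom}
In this section and the next, $f$ is an automorphism of an arbitrary K3 surface $X$.
Besides \eqref{eqn:incl}, the only property of $\mu_f$ that we need is the
following. It goes back to Bedford, Lyubich and Smillie \cite{BLS} for H\'enon
maps, and to Cantat \cite{Cantat1} and Dujardin \cite{Dujardin1} for compact
surfaces; see the survey \cite{Cantat2}.

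\begin{theorem} \label{thm:saddle}
If $X$ is projective and $f$ has positive entropy, then every saddle periodic point
of $f$ that does not lie on a periodic curve belongs to $J^*(f)$.
\end{theorem}
\par
The invariance of volume enters through a standard argument (compare \cite{BS2}),
which we recall.

\begin{lemma} \label{lem:rec}
If $\{f^n\}_{n \ge 0}$ or $\{f^{-n}\}_{n \ge 0}$ is equicontinuous near a point $z$,
then $z \in \Fat(f)$, and there are integers $m_j \to \infty$ such that
$f^{m_j}(z) \to z$ and $f^{-m_j}(z) \to z$.
\end{lemma}
{\it Proof}. By symmetry we treat the first case. Let $W \ni z$ be a component of
the open invariant set where $\{f^n\}_{n \ge 0}$ is locally equicontinuous.
As the volume is finite and invariant, $f^k(W) = W$ for some $k \ge 1$.
Choose $n_j$ with $n_{j+1} - n_j \to \infty$ such that $f^{k n_j}$ converges
locally uniformly on $W$ to a map $h$. This map preserves the volume form, so it is
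locally biholomorphic. Hence a neighborhood $N$ of $h(z)$ lies in
$f^{k n_j}(W) = W$ for large $j$, and $f^{-k n_j}$ converges on $N$ to a local
inverse of $h$. For $m_j := k(n_{j+1} - n_j)$ we get $f^{m_j} \to \mathrm{id}$ on
$N$, and then on $W$ by normality and the identity theorem.
It follows that $f^{-m_j} \to \mathrm{id}$ on $W$ as well.
Finally, each $f^{-n} = \lim_j f^{m_j - n}$ is a limit of forward iterates on $W$,
so $W \subset \Fat(f)$. \qed

Let $p$ be a saddle fixed point of $f$. Its stable and unstable manifolds $W^s(p)$
and $W^u(p)$ are injectively immersed copies of $\bC$. By Lemma \ref{lem:rec} they
are contained in $J(f)$. We assume from now on that $p$ has a
{\sl transverse homoclinic point}, that is, a point other than $p$ where $W^s(p)$
and $W^u(p)$ meet transversally. Let $H(p) \subset J(f)$ be the closure of the set
of all such points. It is invariant and contains $p$.
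By the Birkhoff--Smale theorem $f$ has positive entropy and every point of $H(p)$
is a limit of saddle periodic points. We refer to \cite{KH} for this theorem, the
inclination lemma, and the facts on Anosov maps used later.
\par
By a {\sl disk} we mean a locally closed complex submanifold of $X$ biholomorphic to
the unit disk. A {\sl disk in} $W^u(p)$ is one that is open and relatively compact
for the manifold topology of $W^u(p)$. A disk $L$ is {\sl approximated by}
$W^u(p)$ if every point of $L$ has a neighborhood in $L$ that is a $C^1$-limit of
disks in $W^u(p)$. The same terms are used for $W^s(p)$.
The inclination lemma, applied at a transverse homoclinic point, shows that
\begin{equation} \label{eqn:self}
\mbox{every disk in $W^u(p)$ is a $C^1$-limit of disks in $W^u(p)$ disjoint from it,}
\end{equation}
and similarly for $W^s(p)$. The treatment of tangencies in the next lemma is that
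of \cite[Lemma 6.4]{BLS}.

\begin{lemma} \label{lem:isol}
Let $L^s$ and $L^u$ be disks approximated by $W^s(p)$ and $W^u(p)$ respectively.
Then every isolated point of $L^s \cap L^u$ belongs to $H(p)$.
\end{lemma}
{\it Proof}. By Hurwitz's theorem such a point is a limit of isolated intersection
points of disks in $W^s(p)$ with disks in $W^u(p)$. So we may assume that $L^s$ and
$L^u$ are themselves such disks, and that they are tangent at the given point.
In suitable local coordinates $L^u = \{y = 0\}$ and $L^s = \{y = x^k\}$ with
$k \ge 2$. By \eqref{eqn:self} there are graphs $y = e_j(x)$ in $W^u(p)$, where
$e_j$ has no zeros and $e_j \to 0$ uniformly near $x = 0$.
A holomorphic $k$-th root of $e_j$ tends to $0$ together with its derivative.
Hence $x - e_j(x)^{1/k}$ has a simple zero $x_j \to 0$.
Since $e_j(x_j) \neq 0$, this is also a simple zero of $x^k - e_j(x)$, and it gives
a transverse intersection of $W^s(p)$ and $W^u(p)$. \qed

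\begin{definition} \label{def:reg}
A point $z \in X$ is {\sl $s$-regular} if there is an injective holomorphic
immersion $\xi : \bC \to X$ with $\xi(0) = z$ such that
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[(i)] $\diam f^n(\xi(K)) \to 0$ as $n \to +\infty$, for every compact set
$K \subset \bC$,
\item[(ii)] the image of some neighborhood of $0$ is a disk approximated by $W^s(p)$.
\end{enumerate}
Replacing $f$ by $f^{-1}$ and $W^s(p)$ by $W^u(p)$, we define {\sl $u$-regular}
points. Both kinds of points form invariant subsets of $J(f)$.
\end{definition}
\par
The next lemma is what frees us from controlling angles.

\begin{lemma} \label{lem:cross}
Let $L$ be a disk approximated by $W^u(p)$ that meets $W^s(p)$ transversally at
some point. Then every $s$-regular point on $L$ belongs to $H(p)$.
\end{lemma}
{\it Proof}. Let $z \in L$ be $s$-regular, with immersion $\xi$.
By Lemma \ref{lem:isol} it is enough to show that the closed analytic subset
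$\{(\zeta, w) : \xi(\zeta) = w\}$ of $\bC \times L$ is discrete.
Suppose that it has an irreducible component $\varGamma$ of dimension one.
Since $\xi$ is an injective immersion, $\varGamma$ is the graph
$\zeta = \phi(w)$ of an injective holomorphic function on a non-empty open set
$L' \subset L$. Since $\varGamma$ is closed, $\phi \to \infty$ at every boundary
point of $L'$ in $L$. Thus $1/\phi$, extended by zero outside $L'$, is continuous
on $L \setminus \phi^{-1}(0)$ and holomorphic off its zeros.
By Rad\'o's theorem it is holomorphic. Therefore $L \setminus L'$ has no
accumulation point in $L$.
\par
By Definition \ref{def:reg},(i) and Cauchy's estimates, the derivative of
$f^n|_L$ tends to $0$ at every point of $L'$. At a point where $L$ meets $W^s(p)$
transversally this derivative tends to $\infty$. So all such points lie in
$L \setminus L'$. There is at least one of them, and by \eqref{eqn:self} for
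$W^s(p)$ it is a limit of others. This is a contradiction. \qed

\section{A Criterion for Density} \label{sec:crit}
Fix a distance on $X$ that induces its topology. For $R > 0$ we call a set
$Z \subset X$ {\sl forward $R$-tame} if $\diam f^n(Z) \le R$ for all $n \ge 0$, and
{\sl backward $R$-tame} if this holds for all $n \le 0$.

\begin{definition} \label{def:adm}
A number $R > 0$ is {\sl admissible} for $f$ if there is $R' \ge R$ with the
following properties.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[(i)] Any family of holomorphic maps from a complex manifold to $X$, whose
images have diameters at most $3R'$, is locally equicontinuous.
\item[(ii)] Let $\varDelta \subset \bC$ be a bounded domain and
$\varphi : \overline{\varDelta} \to X$ a continuous map, holomorphic on $\varDelta$,
with $\diam \varphi(\overline{\varDelta}) \le R$.
If $\varphi(\partial \varDelta)$ is forward $R$-tame, then
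$\varphi(\overline{\varDelta})$ is forward $R'$-tame.
\end{enumerate}
\end{definition}
\par
All small numbers are admissible. It is essential for us that this holds uniformly
in a family, even if the family has singular members.

\begin{lemma} \label{lem:adm}
Let $F$ be an automorphism of a complex space $\cX$, equipped with a distance
inducing its topology, and let $\cK \subset \cX$ be a compact invariant set.
There is $R_0 > 0$ such that every $R \in (0, R_0]$ is admissible for the
restriction of $F$ to every invariant K3 surface contained in $\cK$.
\end{lemma}
{\it Proof}. Cover $\cK$ by finitely many relatively compact open sets $U_i$ such
that a neighborhood of $\overline{U}_i$ has a holomorphic embedding $\iota_i$ into
an affine space. Take $R_1 > 0$ so that every subset of $\cK$ of diameter at most
$R_1$ lies in some $U_i$. Take $R' \in (0, R_1/3]$ so that $F$ maps subsets of $\cK$
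of diameter at most $R'$ to sets of diameter at most $R_1$.
Property (i) follows from Montel's theorem.
\par
Let $\varphi : \overline{\varDelta} \to \cK$ be continuous and holomorphic on
$\varDelta$, with image in $U_i$. By the maximum principle
$\iota_i \varphi(\overline{\varDelta})$ lies in the convex hull of
$\iota_i \varphi(\partial \varDelta)$, so the two sets have the same Euclidean
diameter. The map $\iota_i|_{\overline{U}_i}$ and its inverse are uniformly
continuous. Hence there is $R_0 \in (0, R']$, independent of $\varDelta$ and
$\varphi$, such that
$$
\diam \varphi(\overline{\varDelta}) \le R_1 \quad \mbox{and} \quad
\diam \varphi(\partial \varDelta) \le R_0 \qquad \mbox{imply} \qquad
\diam \varphi(\overline{\varDelta}) \le R'.
$$
Applying this to $F^n \circ \varphi$ for $n = 1, 2, \dots$ in turn, we obtain
property (ii). \qed

A {\sl continuum} is a non-empty compact connected set.
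With $p$ as in \S \ref{sec:hom} we consider two conditions.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[(C1)] There are an admissible number $R$ and a number $r > 0$ with the
following property. A continuum of diameter at most $r$ contains an $s$-regular
point unless it is forward $R$-tame, and it contains a $u$-regular point unless it
is backward $R$-tame.
\item[(C2)] There are a continuum $\gamma \subset W^s(p) \cong \bC$ separating $p$
from $\infty$, and disks $L_q$ depending continuously on $q \in \gamma$ in the
$C^1$ topology, such that $L_q$ is approximated by $W^u(p)$ and meets $W^s(p)$
transversally at $q$.
\end{enumerate}

\begin{theorem} \label{thm:crit}
Under conditions $(\mathrm{C1})$ and $(\mathrm{C2})$ we have $J(f) = H(p)$.
In particular the saddle periodic points are dense in $J(f)$.
\end{theorem}
{\it Proof}. Let $z \in J(f)$ and let $B$ be a closed coordinate ball around $z$
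with $\diam B \le r$. By Definition \ref{def:adm},(i) and Lemma \ref{lem:rec}, $B$
is not backward $R$-tame. So it contains a $u$-regular point, which lies in the
closure of $W^u(p)$. As $B$ can be arbitrarily small, $W^u(p)$ is dense in $J(f)$.
Since $H(p)$ is closed and invariant, it remains to show that $H(p)$ contains a
local unstable manifold of $p$.
\par
Take holomorphic coordinates $(x, y)$ at $p$, with $|x|, |y| < 1$, such that
$\{y = 0\}$ and $\{x = 0\}$ are local unstable and stable manifolds and $f$ is
linear along each of them. Suppose that a point $a = (x_0, 0)$ is not in $H(p)$.
Then $a \neq p$. Choose a closed bidisk $V = D \times D'$ centered at $a$,
disjoint from $H(p)$, with $\diam V \le \min\{r, R\}$.
\par
We first build a wall in $V$. Replacing $\gamma$ and the $L_q$ by forward images
and shrinking the $L_q$, we may assume that $\gamma \subset \{x = 0\}$ and that no
$L_q$ meets $\{y = 0\}$. As $\{y = 0\}$ is backward invariant, no $f^n(L_q)$ with
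$n \ge 0$ meets it. The inclination lemma applies uniformly to the compact family
$\{L_q\}$. So for a sufficiently large $n$, which we fix, $f^n(L_q)$ contains a
graph
$$
y = \phi_q(x), \qquad |x| < 1,
$$
through $f^n(q)$, where $\phi_q(x)$ is continuous in $(q, x)$ and takes its values
in $D' \setminus \{0\}$. The wall
$$
Z := \{ (x, \phi_q(x)) : x \in D, \, q \in \gamma \}
$$
is a continuum in $V$. By Lemma \ref{lem:cross}, applied to each graph, it contains
no $s$-regular point. Hence $Z$ is forward $R$-tame by (C1).
\par
We next fill in the wall. By Borsuk's theorem \cite{Kuratowski}, a compact subset of
$\bC^{\times}$ separates $0$ from $\infty$ if and only if its inclusion in
$\bC^{\times}$ is not null-homotopic. The map $q \mapsto \phi_q(0)$ from $\gamma$ to
$\bC^{\times}$ is a constant multiple of the coordinate $y$, so it is not
null-homotopic. For $x \in D$ the map $q \mapsto \phi_q(x)$ is homotopic to it.
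Therefore the image $\gamma_x$ of the latter map separates $0$ from $\infty$.
Let $\varDelta_x$ be the component of $\bC \setminus \gamma_x$ containing $0$.
Then $\overline{\varDelta}_x \subset D'$ and
$\{x\} \times \partial \varDelta_x \subset Z$.
By Definition \ref{def:adm},(ii) each set $\{x\} \times \overline{\varDelta}_x$ is
forward $R'$-tame. As each of them meets $Z$, the tube
$$
T := \bigcup_{x \in D} \{x\} \times \overline{\varDelta}_x
$$
satisfies $\diam f^m(T) \le 2R' + R \le 3R'$ for all $m \ge 0$.
\par
Since $|\phi_q(x)|$ has a positive lower bound on $\gamma \times D$, the tube $T$ is
a neighborhood of $a$. By Definition \ref{def:adm},(i) and Lemma \ref{lem:rec} we
have $f^{-m_j}(a) \to a$ for some $m_j \to \infty$. But $f^{-m}(a) \to p \neq a$.
This contradiction proves the theorem. \qed

\section{Deformations of Kummer Examples} \label{sec:def}
We now fix a projective deformation $(\cX, F)$ of a singular Kummer example.
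Write $A = \bC^2/\varLambda$, let $\kappa : A \to X_0$ be the quotient map, and let
$g_0$ be the automorphism of $A$ inducing $f_0$. Its linear part has eigenvalues
$\alpha$, $\beta$ with $|\alpha| = |\beta|^{-1} > 1$.
The points of $A$ with non-trivial stabilizer in $G$ form a finite $g_0$-invariant
set $\varSigma$, whose image is the set of Du Val singularities of $X_0$.
\par
The assertions of Theorem \ref{thm:main} are unaffected if $F$ is replaced by an
iterate. We may thus assume that $g_0$ commutes with $G$, that it fixes a point
$o \notin \varSigma$, and that in linear coordinates centered at $o$,
$$
g_0(x, y) = (\alpha x, \beta y), \qquad |\alpha| = |\beta|^{-1} \ge 100.
$$
The linear parts of the elements of $G$ are then diagonal, so $G$ acts
isometrically for the norm $\max\{|x|, |y|\}$. We use this norm on $\bC^2$ and the
quotient distances on $A$ and $X_0$. By Hausdorff's extension theorem the distance
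on $X_0$ extends to a distance on $\cX$ inducing its topology.
Subsets and maps of $A$ are lifted to $\bC^2$ when convenient, without change of
notation. Let $N_s$ be the open $s$-neighborhood of $\varSigma$.

\begin{setup} \label{setup}
Choose positive constants $R$, $\ve$, $M$, $s$, in this order, as follows.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item[(i)] $R$ is admissible for all smooth fibers over a compact neighborhood of $0$,
as in Lemma \ref{lem:adm}. Distinct points of $\varSigma \cup \{o\}$ in $\bC^2$ are
at least $10 R$ apart, and non-zero vectors of $\varLambda$ have norm greater than
$2|G|R$. Every sufficiently small $R$ will do.
\item[(ii)] $100 |\alpha| \ve \le R$, and $\kappa$ embeds every closed ball of
radius $10 \ve$ centered outside $N_{R/4}$.
\item[(iii)] $M \ge R$ is so large that every translate in $A$ of
$\{(x, 0) : |x| < \ve/4\}$ meets the image of $\{(0, y) : |y| < M/2\}$, and likewise
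with $x$ and $y$ exchanged. This is possible since both axes are dense in $A$.
\item[(iv)] $s < \ve/10$, and $N_{3s}$ is disjoint from the images of
$\{(0, y) : |y| \le M\}$ and $\{(x, 0) : |x| \le M\}$. This is possible since the
axes contain no periodic point other than $o$.
\end{enumerate}
From now on $t$ lies in a neighborhood of $0$ that depends on these constants and
is shrunk finitely many times, and $X_t$ is assumed to be smooth.
\end{setup}
\par
The preimage in $\bC^2$ of a closed $R$-ball of $X_0$ is a union of closed $R$-balls
whose centers form at most $|G|$ cosets of $\varLambda$. By (i) no component of
this union contains two centers from the same coset. Hence
\begin{equation} \label{eqn:lift}
\diam C \le 2|G|R \quad \mbox{for every connected $C \subset \bC^2$ with
$\diam \kappa(C) \le R$.}
\end{equation}
\par
The map $\cX \to S$ is a submersion along the regular part of $X_0$, so it is
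differentiably trivial near any compact subset of that part.
Composing a trivialization with $\kappa$, we get local diffeomorphisms $\kappa_t$
into $X_t$, defined outside a neighborhood of $\varSigma$ much smaller than $N_s$.
They depend smoothly on $t$, have the same fibers as $\kappa$, and
$\kappa_0 = \kappa$. Through $\kappa_t$ the map $f_t$ lifts, away from $\varSigma$,
to a map close to $g_0$. Interpolating between this lift and $g_0$ by a fixed
cutoff function near $\varSigma$, we obtain diffeomorphisms $g_t$ of $A$ such that
$g_t \to g_0$ in the $C^1$ topology as $t \to 0$ and
\begin{equation} \label{eqn:conj}
f_t^{\pm 1} \circ \kappa_t = \kappa_t \circ g_t^{\pm 1} \qquad \mbox{on} \quad
A \setminus N_s.
\end{equation}
Inside $N_s$ no relation between $f_t$ and $g_t$ is used. We may assume that
\begin{equation} \label{eqn:close}
|g_t^{\pm 1} - g_0^{\pm 1}| \le \ve/10 \qquad \mbox{on} \quad \bC^2.
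\end{equation}
\par
For $t$ near $0$ the map $g_t$ is Anosov. Its stable leaves in $\bC^2$ are graphs
over the $y$-axis, with Lipschitz constants less than $1$ that tend to $0$ with $t$,
and $g_t$ contracts distances in them by a factor of at least $50$.
Let $L^s(z)$ be the part of the stable leaf of $z$ over $|y - y(z)| < \ve/2$.
It depends continuously on $z$ in the $C^1$ topology.
We define $L^u(z)$ in the same way from $g_t^{-1}$ and $x$.
Let $o_t$ be the fixed point of $g_t$ near $o$, and put
$$
p := \kappa_t(o_t), \qquad
K^{\pm} := \{ z \in A : \mbox{$g_t^{\pm n}(z) \notin N_{\ve}$ for all $n \ge 0$} \}.
$$
Then $p$ is a saddle fixed point of $f_t$, and the sets $K^{\pm}$ are closed.

\begin{lemma} \label{lem:leaf}
The point $p$ has a transverse homoclinic point.
If $z \in K^+$, then $\kappa_t(L^s(z))$ is a disk approximated by $W^s(p)$ and
$\kappa_t(z)$ is $s$-regular. If $z \in K^-$, then $\kappa_t(L^u(z))$ is a disk
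approximated by $W^u(p)$ and $\kappa_t(z)$ is $u$-regular.
\end{lemma}
{\it Proof}. Let $P^s$ and $P^u$ be the images in $A$ of the pieces of radius $M$
of the stable and unstable leaves of $o_t$. They are forward and backward invariant
respectively. By Setup \ref{setup},(iii)--(iv), for $t$ near $0$ they avoid
$N_{2s}$, every $L^u(z)$ meets $P^s$, and every $L^s(z)$ meets $P^u$.
By \eqref{eqn:conj} we have $\kappa_t(P^s) \subset W^s(p)$ and
$\kappa_t(P^u) \subset W^u(p)$. Take $z$ in the local unstable leaf of $o_t$, at
distance $\ve$ from $o_t$. A point of $L^u(z) \cap P^s$ then gives a transverse
homoclinic point of $p$.
\par
Let $z \in K^+$. For $n \ge 1$ choose $w_n \in L^u(g_t^n(z)) \cap P^s$ and put
$z_n := g_t^{-n}(w_n)$, so that $z_n \to z$. If $z' \in L^s(z_n)$ and
$0 \le k \le n$, the distance between $g_t^k(z')$ and $g_t^k(z)$ is at most
$$
(50^{-k} + 50^{k-n}) \, \ve/2 < 0.6 \, \ve.
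$$
For $k > n$ the point $g_t^k(z')$ is within $50^{-n} \ve$ of $P^s$.
So for large $n$ the forward orbit of $L^s(z_n)$ avoids $N_s$, and it eventually
enters $L^s(o_t)$. By \eqref{eqn:conj}, $\kappa_t(L^s(z_n))$ is a disk in $W^s(p)$.
These disks converge in the $C^1$ topology to $\kappa_t(L^s(z))$.
The tangent planes of the limit are therefore complex lines, and it is a disk
approximated by $W^s(p)$.
\par
The same holds for $D_n := \kappa_t(L^s(g_t^n(z)))$ for each $n \ge 0$.
The coordinate $y$ identifies $D_n$ with a round disk of radius $\ve/2$, in a
bi-Lipschitz manner with constants independent of $n$. Under this identification
$f_t(D_{n-1})$ lies in the concentric disk of radius $\ve/100$.
So consecutive members of the increasing sequence $f_t^{-n}(D_n)$ are separated by
annuli whose moduli are bounded below, and their union is an injectively immersed
copy of $\bC$. A compact subset of it lies in some $f_t^{-n}(D_n)$, so the diameters
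of its forward images tend to $0$. Thus $\kappa_t(z)$ is $s$-regular.
The case $z \in K^-$ is symmetric. \qed

\section{Horizontal and Vertical Continua} \label{sec:cont}
To verify (C1) and (C2) we show that $K^{\pm}$ meet all continua of a suitable
shape. The nested selection below is in the spirit of the games used by Dani
\cite{Dani} to find non-dense orbits of toral endomorphisms. Following the growth
of continua, rather than of pairs of points, is the idea behind continuum-wise
expansiveness \cite{Kato}. We use the {\sl boundary bumping theorem}
\cite{Kuratowski}: if a continuum $C$ is not contained in a closed set $B$, then
every component of $C \cap B$ meets $\partial B$.

\begin{definition} \label{def:hv}
Let $C \subset \bC^2 \setminus N_{\ve}$ be a continuum with $\diam C \le 2 \ve$.
It is {\sl horizontal} if $\diam x(C) \ge \ve$, and {\sl vertical} if
$\diam y(C) \ge \ve$.
\end{definition}

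\begin{lemma} \label{lem:game}
Every horizontal continuum meets $K^+$. Every vertical continuum meets $K^-$.
\end{lemma}
{\it Proof}. Let $C$ be horizontal. We claim that $C' := g_t(C)$ contains a
horizontal continuum. By \eqref{eqn:close},
$$
\diam x(C') \ge 10 \ve, \qquad \diam y(C') < \ve, \qquad
\diam C' \le 3 |\alpha| \ve \le R.
$$
So at most one point $\sigma \in \varSigma$ is within distance $\ve$ of $C'$.
Choose $w \in C'$ with $|x(w) - x(\sigma)| \ge 5 \ve$; if there is no such $\sigma$,
take any $w \in C'$. Let $B$ be the closed $\ve$-ball around $w$, and let $C''$ be
the component of $C' \cap B$ containing $w$. It avoids $N_{\ve}$ and meets
$\partial B$. Since $\diam y(C'') < \ve$, it meets $\partial B$ at a point where
$|x - x(w)| = \ve$. So $C''$ is horizontal, as claimed.
\par
We thus get horizontal continua $C_n$ with $C_0 = C$ and
$C_{n+1} \subset g_t(C_n)$. The non-empty compact sets $g_t^{-n}(C_n)$ decrease, and
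their intersection lies in $C \cap K^+$. The vertical case is symmetric. \qed

\begin{lemma} \label{lem:C2}
The map $f_t$ satisfies condition $(\mathrm{C2})$.
\end{lemma}
{\it Proof}. Identify the stable leaf of $o_t$ in $\bC^2$ with $\bC$ by means of
$\zeta = y - y(o_t)$. The annulus $Q := \{\ve \le |\zeta| \le 5 \ve\}$ in this leaf
avoids $N_{\ve}$. Any path from $0$ to $\infty$ passes through a point $\zeta_0$
with $|\zeta_0| = 3 \ve$. The piece of the path from $\zeta_0$ to its next point on
$|\zeta - \zeta_0| = \ve$ is a vertical continuum in $Q$, so it meets $K^-$ by
Lemma \ref{lem:game}. Hence the compact set $Q \cap K^-$ separates $0$ from $\infty$.
If a compact subset of the sphere separates two points, then so does one of its
components \cite{Kuratowski}. Let $\gamma'$ be such a component.
By Lemma \ref{lem:leaf}, the continuum $\kappa_t(\gamma')$ and the disks
$\kappa_t(L^u(z))$, $z \in \gamma'$, are as required. \qed

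The next lemma takes care of all orbits that pass near the singularities.
It uses nothing about the dynamics there except the continuity of $F^{\pm 1}$.

\begin{lemma} \label{lem:grow}
There is $r > 0$ such that for all $t$ near $0$ and every continuum
$C \subset X_t$ the following hold.
\begin{enumerate}
\setlength{\itemsep}{-1pt}
\item If $\diam C \ge R$, then $C$ contains the $\kappa_t$-image of a horizontal or
a vertical continuum.
\item If $\diam C \le r$ and $C$ is not forward $R$-tame, then some $f_t^n(C)$ with
$n \ge 0$ contains the $\kappa_t$-image of a horizontal continuum.
\item If $\diam C \le r$ and $C$ is not backward $R$-tame, then some $f_t^{-n}(C)$
with $n \ge 0$ contains the $\kappa_t$-image of a vertical continuum.
\end{enumerate}
\end{lemma}
{\it Proof}. Let $t_j \to 0$ and let $Y_j \subset X_{t_j}$ be any continua with
$\diam Y_j \ge R$. After passing to a subsequence, $Y_j$ converges in the Hausdorff
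distance to a continuum $Y \subset X_0$ with $\diam Y \ge R$.
The open balls of radius $R/3$ around the singular points are disjoint, so they do
not cover $Y$. Choose $w \in \bC^2 \setminus N_{R/3}$ with $\kappa(w) \in Y$, and
points $w_j \to w$ with $\kappa_{t_j}(w_j) \in Y_j$.
Let $B_j$ be the closed $\ve$-ball around $w_j$. For large $j$ it avoids $N_{\ve}$,
and $\kappa_{t_j}$ embeds it onto a set of diameter less than $R$.
By the boundary bumping theorem there is a continuum $E_j \subset B_j$ that joins
$w_j$ to $\partial B_j$ and satisfies $\kappa_{t_j}(E_j) \subset Y_j$.
It is horizontal or vertical.
\par
Assertion (1). If it fails for a sequence $t_j \to 0$, the construction above,
applied to the offending continua, gives a contradiction.
\par
Assertion (2). If no $r$ and no neighborhood of $0$ will do, there are
counterexamples $C_j \subset X_{t_j}$ with $t_j \to 0$ and $\diam C_j \to 0$.
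Let $n_j \ge 0$ be the least integer for which $Y_j := F^{n_j}(C_j)$ has diameter
greater than $R$. By uniform continuity $n_j \to \infty$.
Apply the construction to these $Y_j$. For each fixed $m \ge 1$ we have
$\diam F^{-m}(Y_j) \le R$ for large $j$, and so $\diam f_0^{-m}(Y) \le R$.
Passing to a subsequence, we may assume that $E_j$ converges to a continuum $E$.
Then $\kappa(E) \subset Y$, and \eqref{eqn:lift} gives
$$
|\alpha|^m \diam y(E) \le \diam g_0^{-m}(E) \le 2|G|R \qquad \mbox{for all}
\quad m \ge 1.
$$
Hence $\diam y(E) = 0$. For large $j$ we get $\diam y(E_j) < \ve$, so $E_j$ is
horizontal. This contradicts the choice of $C_j$.
Assertion (3) is symmetric. \qed

\begin{proposition} \label{prop:JH}
For $t$ near $0$ with $X_t$ smooth, we have $J(f_t) = H(p)$, and every component of
$\Fat(f_t)$ has diameter at most $R$.
\end{proposition}
{\it Proof}. The sets of $s$-regular and of $u$-regular points are invariant, so
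(C1) follows from Lemmas \ref{lem:leaf}, \ref{lem:game} and
\ref{lem:grow},(2)--(3). Condition (C2) is Lemma \ref{lem:C2}.
Thus $J(f_t) = H(p)$ by Theorem \ref{thm:crit}.
A Fatou component of diameter greater than $R$ would contain an arc of diameter
greater than $R$. By Lemmas \ref{lem:grow},(1), \ref{lem:game} and \ref{lem:leaf}
this arc would contain an $s$-regular or a $u$-regular point.
But such points lie in $J(f_t)$. \qed

\section{Julia Sets and Fatou Components} \label{sec:JF}
Two further lemmas are needed for Theorem \ref{thm:main}.

\begin{lemma} \label{lem:curve}
For $t$ near $0$ the map $f_t$ has no periodic curve.
\end{lemma}
{\it Proof}. Let $\mathcal{L}$ be a relatively ample line bundle on $\cX$.
The Chern class of its pull-back to $A$ is a positive definite Hermitian form $h$.
For a large $n$ the form $(g_0^n)^* h + (g_0^{-n})^* h - 3h$ is positive definite.
Since $\kappa$ is finite, the line bundle
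$(F^n)^* \mathcal{L} \otimes (F^{-n})^* \mathcal{L} \otimes \mathcal{L}^{-3}$ is
ample on $X_0$, and hence on $X_t$ for $t$ near $0$.
On the union $C$ of a cycle of periodic curves its degree would be
$-\mathcal{L} \cdot C < 0$. \qed

\begin{lemma} \label{lem:rank}
For $t$ near $0$ with $X_t$ smooth, every component of $\Fat(f_t)$ has rank one.
\end{lemma}
{\it Proof}. We can cover $X_0$ by finitely many open sets $U_i \subset \cX$, each
embeddable in an affine space, such that for these $t$ the set $U_i \cap X_t$ is
diffeomorphic to a ball or to the Milnor fiber of a Du Val singularity.
Thus $U_i \cap X_t$ contains no compact curve, and its second homology has no
non-zero class of self-intersection zero. Take $R$ in Setup \ref{setup} smaller
than a Lebesgue number of this cover on a compact neighborhood of $X_0$.
By Proposition \ref{prop:JH} each Fatou component $W$ then lies in some
$U_i \cap X_t$.
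\par
The rank of $W$ is positive because $f_t$ has infinite order. Suppose that it is at
least two. As $\delta(f_t)$ is a root of unity, a real $2$-torus acts effectively on
$W$ by biholomorphisms preserving $\eta$. Let $V_1$ and $V_2$ be the holomorphic
vector fields whose real flows generate this action, and let $O$ be a free orbit.
The two fields commute and preserve $\eta$, so $c := \eta(V_1, V_2)$ is constant.
If $c = 0$, the tangent planes of $O$ are complex lines and $O$ is a compact curve,
which is impossible. If $c \neq 0$, then $\int_O \eta \neq 0$, so the class of $O$
in $H_2(U_i \cap X_t)$ is non-zero. In this case $\sqrt{-1} \, V_1$ is nowhere
tangent to $O$, so $O$ has self-intersection zero. This is impossible too. \qed

{\it Proof of Theorem $\ref{thm:main}$}. The entropy of $f_t$ is positive since $p$
has a transverse homoclinic point. The exceptional curves of a Kummer example are
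periodic, so $f_t$ is not one by Lemma \ref{lem:curve}. This proves (1).
By Proposition \ref{prop:JH} the saddle periodic points are dense in $J(f_t)$.
By Theorem \ref{thm:saddle} and Lemma \ref{lem:curve} all of them lie in
$J^*(f_t)$. Together with \eqref{eqn:incl} this proves (2).
Assertion (3) follows from (2), Lemma \ref{lem:rank} and Proposition \ref{prop:JH},
since $R$ can be taken arbitrarily small. \qed

\begin{remark} \label{rem:hyp}
The map $f_t$ is not hyperbolic on $J(f_t)$. Indeed, $W^s(p)$ and $W^u(p)$ are dense
subsets of $J(f_t)$. If this set were hyperbolic, it would contain the local stable
and unstable manifolds of all its points, so it would be open and equal to $X_t$.
But tori are the only compact complex surfaces with a holomorphic Anosov
diffeomorphism \cite{Ghys}. As $f_t$ preserves volume, it has no dominated splitting
on $J(f_t)$ either.
\end{remark}

\begin{remark} \label{rem:open}
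A periodic point in a rotation domain of rank one is fixed by the circle action, so
such points are nowhere dense. Hence, for $f_t$ as in Theorem \ref{thm:main}, the
following are equivalent: $\mu_{f_t}$ has full support; the periodic points are
dense in $X_t$; there is no rotation domain of rank one.
We expect these conditions to hold for generic $t$, but we have not proved this.
\end{remark}

\section{Wehler Surfaces and Picard Numbers} \label{sec:ex}
It remains to exhibit deformations with smooth fibers. We begin with a classical
model of a Kummer surface. Let $E$ be an elliptic curve
$v^2 = P(u) := u^3 + c_1 u + c_0$, and let $u : E \to \bP^1$ be the quotient by $\pm 1$.
By the addition formula, the image $X_0$ of the map
$$
E \times E \to (\bP^1)^3, \qquad (a, b) \mapsto (u(a), \, u(b), \, u(a+b))
$$
is the surface of degree $(2,2,2)$ with equation
\begin{equation} \label{eqn:sum}
(u_1 - u_2)^2 u_3^2 - 2 \{ (u_1 + u_2)(u_1 u_2 + c_1) + 2 c_0 \} u_3
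+ (u_1 u_2 - c_1)^2 - 4 c_0 (u_1 + u_2) = 0.
\end{equation}
Its three projections to $(\bP^1)^2$ are finite, because the corresponding maps from
$E \times E$ are. The discriminant of \eqref{eqn:sum} in $u_3$ is
$16 P(u_1) P(u_2)$, which defines a reduced curve of degree $(4,4)$.
So $X_0$ is normal, and the finite birational map $(E \times E)/\{\pm 1\} \to X_0$ is
an isomorphism. The three involutions of $X_0$ are induced by
\begin{equation} \label{eqn:inv}
\sigma_1(a, b) = (-a - 2b, \, b), \qquad \sigma_2(a, b) = (a, \, -2a - b), \qquad
\sigma_3(a, b) = (a, \, -b).
\end{equation}
For example, $\sigma_1 \sigma_2 \sigma_3$ is induced by
$(a, b) \mapsto (3a - 2b, \, b - 2a)$, whose eigenvalues are $2 \pm \sqrt{5}$.
\par
To reach all Picard numbers we use the period map, which in fact smooths every
singular Kummer example.

\begin{proposition} \label{prop:def}
Let $(X_0, f_0)$ be a singular Kummer example and let $d$ be the degree over $\bQ$ of
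$\lambda := |\alpha|^2$. Some iterate of $f_0$ has a projective deformation over a
base of dimension $20 - d$ in which, for each $r$ with $d \le r \le 20$, there are
smooth fibers of Picard number $r$ arbitrarily close to $X_0$.
\end{proposition}
{\it Proof}. Let $Y \to X_0$ be the minimal resolution and $\hat{f}$ the lift of
$f_0$, so that $\lambda(\hat{f}) = \lambda$. Let $N \subset \Pic(Y)$ be the kernel
of $\chi(\hat{f}^*)$, where $\chi$ is the minimal polynomial of $\lambda$.
It has signature $(1, d-1)$ and is orthogonal to the exceptional curves.
Its complement $N^{\perp}$ in $H^2(Y, \bZ)$ has signature $(2, 20-d)$, and
$\hat{f}^*$ preserves the positive plane spanned by the real and imaginary parts of
the period. So $\hat{f}^*$ has finite order on $N^{\perp}$, and after passing to an
iterate it is the identity there. The real span of $N$ contains the eigenclasses
given by the Hermitian forms $|x|^2$ and $|y|^2$ on $A$. Approximating their sum,
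we find a class $\ell \in N$ pulled back from an ample line bundle on $X_0$.
\par
Let $\cY \to S$ be the part of the Kuranishi family of $Y$ over which $N$ stays of
type $(1,1)$. The local Torelli theorem identifies $S$ with an open subset of the
period quadric in $\bP(N^{\perp} \otimes \bC)$. By universality $\hat{f}$ acts on
the Kuranishi family, compatibly with the period map. It therefore fixes $S$
pointwise and acts on $\cY$ over $S$.
\par
Since $X_0$ has rational singularities, after shrinking $S$ the family $\cY$ blows
down to a flat deformation $\cX \to S$ of $X_0$ (see \cite{BW}).
The blow-down contracts exactly those compact curves in the fibers that lie near
the exceptional set of $Y$, so the automorphism descends to $\cX$.
The line bundle $\ell$ extends to $\cY$ and is trivial near the exceptional set.
It descends to a line bundle on $\cX$ that is ample on $X_0$, hence relatively ample
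near $X_0$. A contracted curve has as its class one of the finitely many roots in
the lattice spanned by the exceptional curves. So $X_t$ is smooth outside finitely
many hypersurfaces of $S$.
\par
Periods whose positive plane is rational are dense in $S$. Take such a period $t_1$
off these hypersurfaces and as close to $0$ as desired. Let
$T \subset N^{\perp} \otimes \bQ$ be a subspace of dimension $22 - r$ containing its
plane. For a very general period $t \in S \cap \bP(T \otimes \bC)$ near $t_1$, the
rational transcendental lattice of $X_t$ is $T$. Hence $\rho(X_t) = r$. \qed

{\it Proof of Theorem $\ref{thm:ex}$}. Let $S \subset \bP^{26}$ be a small
neighborhood of the surface \eqref{eqn:sum} and $\cX \to S$ the universal
hypersurface. Finiteness of the three projections is an open condition, so
$\sigma_1$, $\sigma_2$, $\sigma_3$ act on $\cX$. Let $F$ be a word in them that has
positive entropy on the smooth fibers. The intersection numbers
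$(F^n)^* \mathcal{L} \cdot \mathcal{L}$, for a relatively ample $\mathcal{L}$, are
the same on all fibers, so they grow exponentially on $X_0$ too.
By \eqref{eqn:inv}, $(X_0, F|_{X_0})$ is then a singular Kummer example.
Theorem \ref{thm:main} gives the first assertion.
For the second, take the singular Kummer example defined by
$\sigma_1 \sigma_2 \sigma_3$, for which $\lambda = 9 + 4 \sqrt{5}$ and $d = 2$,
and apply Theorem \ref{thm:main} to the deformation in Proposition \ref{prop:def}.
\qed

\begin{remark} \label{rem:nonproj}
Theorem \ref{thm:crit} does not require $X$ to be projective. However, an
automorphism for which $\delta(f)$ is not a root of unity has no non-trivial
deformation, so the examples with Siegel disks in \cite{McMullen,Oguiso,IT} cannot
be reached by the argument of \S \ref{sec:def} and \S \ref{sec:cont}.
We do not know whether $J = J^*$ holds for them.
\end{remark}

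\end{document}
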